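\documentclass[reqno]{amsart}
\usepackage{amssymb,mathrsfs,enumerate}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\T{\mathbb T}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\N{\mathbb N}\def\PP{\mathbb P}
\def\div{\operatorname{div}}\def\Id{\mathrm{Id}}\def\id{\mathrm{id}}\def\dif{\mathrm d}
\def\cB{\mathcal B}\def\cS{\mathcal S}\def\cL{\mathcal L}\def\cF{\mathcal F}
\def\cC{\mathcal C}\def\cG{\mathcal G}\def\cK{\mathcal K}\def\cI{\mathcal I}\def\cR{\mathcal R}
\def\sB{\mathsf B}\def\sL{\mathsf L}\def\sN{\mathsf N}\def\sk{\mathsf k}\def\sP{\mathsf P}
\def\eps{\varepsilon}\def\tn{\widetilde\nabla}\def\mb{\overline m}\def\bU{\mathbf U}
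\allowdisplaybreaks

\begin{document}

\title[A Sobolev Onsager theorem]{A Sobolev Onsager theorem and non-conservation of helicity for the Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the incompressible Euler equations on $\T^d$, $d=2,3$,
\[
\partial_tu+\div(u\otimes u)+\nabla\sP=0,\qquad \div u=0,
\]
in the $L^2$-based Sobolev scale. For every $\vartheta<2/3$, we show that any two smooth divergence-free fields with the same mean are joined by a weak solution $u\in C([0,1],H^\vartheta)$. Earlier constructions of non-conservative solutions in this class require $\vartheta<1/2$. In two dimensions the result is sharp: all solutions in $C_tH^\vartheta_x$ conserve energy if and only if $\vartheta\ge2/3$. In three dimensions it gives solutions whose helicity is classically defined and continuous in time, but not constant. The result carries over to probabilistically strong solutions under linear multiplicative noise. The proof is a convex integration scheme built from thin jets that follow geodesics of closed hypersurfaces.
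\end{abstract}

\subjclass[2020]{35Q31; 76B03; 60H15}
\keywords{Euler equations, Onsager theorem, Helicity, Intermittency, Convex integration.}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and Motivation}
Onsager \cite{Ons49} predicted that $1/3$ is the critical H\"older exponent for energy conservation in an ideal fluid. Conservation above $1/3$ was proved in \cite{CET94}. The convex integration program of De Lellis and Sz\'ekelyhidi \cite{DLS13} led to counterexamples below $1/3$ in three dimensions \cite{Ise18,BDLSV19} and in two dimensions \cite{GR24}. L\"u, L\"u and Zhu \cite{LLZ25} showed that the threshold is unchanged by additive noise.

One motivation given in \cite{LLZ25} is the link with Kolmogorov's theory, where the relevant hypotheses are Sobolev bounds \cite{HPZZ25}. Indeed, the energy spectrum measures regularity in $L^2$, and for an intermittent flow this is larger than the H\"older regularity. On the Sobolev scale the Onsager problem has remained open. Solutions in $C_tH_x^\vartheta$ conserve energy if $\vartheta\ge(d+2)/6$ \cite{SF75,CCFS08}. This exponent is $2/3$ for $d=2$ and $5/6$ for $d=3$. In the other direction, Buckmaster, Masmoudi, Novack and Vicol \cite{BMNV23} and Novack and Vicol \cite{NV23} constructed non-conservative solutions on $\T^3$ for every $\vartheta<1/2$. To our knowledge, no exponent $\vartheta\ge1/2$ has been reached.

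The value $1/2$ is special for two reasons. First, bounded solutions in $C_tH_x^{1/2}$ conserve energy, so a counterexample must have larger velocities on smaller scales. Second, $H^{1/2}$ is the space on which the helicity
\[
\mathscr H(u)=\langle\operatorname{curl}u,u\rangle_{H^{-1/2},H^{1/2}},
\]
the other quadratic invariant of the 3D equations, is defined and continuous. Helicity is conserved under $2/3$ of a derivative in $L^3$, in the precise sense of \cite{CCFS08}, and it is expected not to be conserved in general; see \cite{BV21,BMNV23}. Giri, Kwon and Novack \cite{GKN26} recently prescribed a generalized helicity, which they define for rougher flows. This leaves the following questions.

\begin{problem}\label{prob}
\begin{enumerate}[(a)]
\item What is the threshold for energy conservation in $C_tH^\vartheta_x$? Is it larger than $1/2$?
\item Can a solution in $C_tH^{1/2}_x$ on $\T^3$ change its helicity?
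\end{enumerate}
\end{problem}

We determine the threshold in (a) for $d=2$, show that it is at least $2/3$ for $d=3$, and answer (b) positively.

\subsection{Main results}
Let $d\in\{2,3\}$ and $\T^d=\R^d/\Z^d$. We consider
\begin{equation}\label{euler}
\partial_tu+\div(u\otimes u)+\nabla\sP=0,\qquad\div u=0 .
\end{equation}

\begin{definition}\label{def:weak}
A divergence-free $u\in C([0,1],L^2(\T^d,\R^d))$ is a weak solution of \eqref{euler} if
\[
\langle u(t),\psi\rangle=\langle u(0),\psi\rangle+\int_0^t\langle u,u\cdot\nabla\psi\rangle\,\dif t'
\]
for all $t$ and all smooth divergence-free $\psi$.
\end{definition}

The rigid part is known \cite{SF75,CET94,CCFS08}. Its short proof is recalled in Section~\ref{s:rigid}.

\begin{theorem}\label{thm:rigid}
For every weak solution $u\in C([0,1],H^{(d+2)/6}(\T^d))$, the norm $\|u(t)\|_{L^2}$ is constant.
\end{theorem}

Our main result is the flexible part.

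\begin{theorem}\label{thm:main}
Let $d\in\{2,3\}$ and $0<\vartheta<2/3$. Let $u^{in},u^{out}$ be smooth divergence-free fields on $\T^d$ with the same mean. Then \eqref{euler} has a weak solution
\[
u\in C([0,1],H^\vartheta(\T^d,\R^d)),\qquad u(0)=u^{in},\quad u(1)=u^{out}.
\]
It is smooth outside a compact set of times of measure zero contained in $(0,1)$.
\end{theorem}

Take $u^{in}=0$ and $u^{out}\neq0$. For $d=3$ take $u^{out}=(\sin2\pi x_3,\cos2\pi x_3,0)$, whose helicity is $2\pi$. This gives the announced answers to Problem~\ref{prob}.

\begin{corollary}
\begin{enumerate}[(a)]
\item All weak solutions in $C([0,1],H^\vartheta(\T^2))$ conserve energy if and only if $\vartheta\ge2/3$.
\item For every $\vartheta\in[1/2,2/3)$ there is a weak solution in $C([0,1],H^\vartheta(\T^3))$ that conserves neither energy nor helicity.
\end{enumerate}
\end{corollary}

The theorem also applies to the Cauchy problem, with or without linear multiplicative noise of the kind studied in \cite{GHV14}. Let $B$ be a real Brownian motion, let $\nu\in\R$, and consider the Stratonovich equation
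\begin{equation}\label{seuler}
\dif u+\div(u\otimes u)\,\dif t+\nabla\sP\,\dif t=\nu\,u\circ\dif B,\qquad\div u=0 .
\end{equation}
For smooth solutions, $e^{-2\nu B}\|u\|_{L^2}^2$ and, if $d=3$, $e^{-2\nu B}\mathscr H(u)$ are constant in time.

\begin{corollary}\label{cor:sto}
Let $0<\vartheta<2/3$ and $\nu\in\R$. From every smooth divergence-free datum, \eqref{seuler} has infinitely many analytically weak solutions that are adapted to $B$, have paths in $C([0,\infty),H^\vartheta)$, and almost surely violate each of these conservation laws.
\end{corollary}

\begin{remark}
For $d=3$ the range $2/3\le\vartheta<5/6$ remains open. We do not claim that the energy of our solutions is monotone, and we do not treat the additive noise of \cite{LLZ25}.
\end{remark}

\subsection{Ideas of the proofs}
Choose units in which the background flow has length, time and velocity scale one, and suppose that a Reynolds stress of size $m\ll1$ is to be cancelled. We use thin sheets of thickness and volume fraction about $1/\kappa$, in which the fluid moves with speed $J=(m\kappa)^{1/2}$. Starting and stopping such jets takes a force of $L^1$-size $J/\kappa=m/J$. If $J\gg1$, this is much smaller than the force $m$ which the jets exert on average.

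For straight jets with modulated amplitude this gain is lost. Their self-interaction is a tangential force, concentrated on the jets, which again has $L^1$-size $m$. We therefore let the jets run at constant speed along \emph{geodesics of closed hypersurfaces}. Their self-interaction is then normal to the sheets, and to leading order it is balanced by a jump of the pressure. What remains produces a weak wake, which we remove scale by scale. For $d=3$ the hypersurfaces are tori. A finite-order KAM argument restores the geodesic foliation when the flow deforms them.

The exponent arises as follows. The new stress has $L^1$-size $J\kappa^{-2}$. We let its effect accumulate during one lap, which takes time $1/J$, and then apply it in a pulse of length $1/(\kappa J)$. In the units of the jet, the stress in this pulse has size $1/J$. The construction reproduces itself if $m=1/J$, that is, $J=\kappa^{1/3}$. Then $J\kappa^{-2}=m\kappa^{-4/3}$, which corresponds to $H^{2/3}$.

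Two further devices make this rigorous. Different jets receive their pulses at different times, so at each time the stress is sparse. We measure sparseness by a single $\ell^p$ sum with $p<1$. Such a sum does not tolerate the tails created by the pressure, so we solve for all correctors to high order. Only quadratic tails then survive.

\subsection{Further relevant literature}
Several ingredients are adapted from earlier work. The gluing of exact solutions is due to \cite{Ise18,BDLSV19}, and its iteration on a Cantor set of times to \cite{BCV22}. Separating building blocks in time and compensating by a temporal corrector goes back to \cite{CL22,GR24}. The separate treatment of intermediate frequencies is central in \cite{BMNV23,NV23,GKN23}, and asynchronous building blocks appear in \cite{BCK24a}. Our profile equations belong to large amplitude geometric optics, see \cite{Che06}. Lemma~\ref{lem:shell} uses a finite-order version of Moser's argument for minimal foliations \cite{Mos88}.

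Higher spatial regularity is known if one allows an external force \cite{BHP23}, or only low integrability in time \cite{CL22}. For two-dimensional flows with vorticity in $L^p$, see \cite{BCK24b} for flexibility and \cite{Huy26} for rigidity. The recent non-unique solutions of \cite{Cho26,Coi26,HQSZ26} with vorticity in $L^p$ for large $p$ are more regular than ours, but they start from non-smooth data and conserve energy.

\subsection{Organization of the paper}
Section~\ref{s:pre} fixes notation and parameters. Section~\ref{s:main} states the iterative proposition and deduces the main results. The proposition is proved in Sections~\ref{s:1}--\ref{s:3}, and Theorem~\ref{thm:rigid} in Section~\ref{s:rigid}. Appendix~\ref{a:shell} constructs the geodesic foliations. Appendix~\ref{a:prof} contains estimates for Fourier multipliers on the circle.

\section{Preliminaries}\label{s:pre}

\subsection{Notations}
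We denote by $\PP$ the projection onto divergence-free fields of mean zero. For $F$ of mean zero, the symmetric tensor
\[
\cR F=\nabla\Delta^{-1}F+(\nabla\Delta^{-1}F)^T-(\div\Delta^{-1}F)\Id
\]
satisfies $\div\cR F=F$. On a torus of side $L$, the norm of $\cR$ on $L^\infty$ is at most $CL$.

For an interval $I$, let $aI$ be the concentric interval of length $a|I|$. With $k_0$ as in \eqref{par1} below, we put
\[
\|F\|_{I,r,Q}=\max_{j+|\alpha|\le k_0}|I|^jr^{|\alpha|}\sup_{I\times Q}|\partial_t^j\partial_x^\alpha F|.
\]
The symbol $\partial^k$ stands for any derivative of order $k$ in $(t,x)$.

We use the following gluing identity. Let $\tilde v$ solve \eqref{euler} with a force $\mathfrak e$ of mean zero, let $\hat v$ be an exact solution with the same mean, and let $\zeta=\zeta(t)$. Then $(1-\zeta)\tilde v+\zeta\hat v$ solves \eqref{euler} with force $\div R^{\rm glue}$, where
\begin{equation}\label{glue}
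R^{\rm glue}=\cR\big(\zeta'(\hat v-\tilde v)+(1-\zeta)\mathfrak e\big)-\zeta(1-\zeta)(\hat v-\tilde v)\otimes(\hat v-\tilde v).
\end{equation}

\subsection{Parameters and their restrictions}
We may assume $1/2\le\vartheta<2/3$. Set
\begin{equation}\label{par1}
\sigma=\frac12\Big(\frac23-\vartheta\Big),\quad s=\frac23-\sigma,\quad p=\frac d{2d+2},\quad\gamma=\frac{3p}{4-3p},\quad\iota=\frac\sigma{100},\quad k_0=\lceil50\iota^{-4}\rceil .
\end{equation}
Thus $(p,\gamma)=(\frac13,\frac13)$ for $d=2$ and $(p,\gamma)=(\frac38,\frac9{23})$ for $d=3$. To a small length $r$ with $1/r\in\N$ we associate
\begin{equation}\label{par2}
\delta_0=r^\iota,\qquad\mu=r^{-\iota^2},\qquad T=r^{\iota^3},\qquad\eps=\lceil r^{-\iota^4}\rceil^{-1},\qquad\rho=\eps^4r .
\end{equation}
Then $r\ll\delta_0\ll\mu^{-1}\ll T\ll\eps\ll1$, each being about the $\iota$-th power of the previous one, and $\eps^{k_0}\le r^{50}$.

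Expansions are truncated at an order $M=M(\vartheta)$, fixed in Subsection~\ref{ss:new}. We write $A\lesssim A'$ if $A\le C|\log r|^CA'$, where $C$ depends only on $\vartheta$, on $M$, and on the orders of differentiation and decay involved. We write $A\sim A'$ for two-sided bounds without logarithms. The upper bound $r_0(\vartheta)$ on $r$ is chosen last, so any fixed positive power of $r$ absorbs the finitely many implicit factors that matter.

A function is \emph{negligible}, written $F\approx0$, if its derivatives of each order $k$, in all its variables, are $\lesssim r^{-C_k}\eps^M$ with $C_k$ independent of $M$.

\section{Main iterative proposition and proof of Theorem~\ref{thm:main}}\label{s:main}

\subsection{Main iterative proposition}
We work with smooth solutions on $[0,1]\times\T^d$ of
\begin{equation}\label{ER}
\partial_tv+\div(v\otimes v)+\nabla\sP=\div R,\qquad\div v=0,\qquad R=R^T .
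\end{equation}
The stress is supported in finitely many time intervals, each of which has its own length scale.

\begin{definition}
Let $\cC\ge1$ and $1/r\in\N$. For a closed interval $I$, put $U=r/|I|$ and $m_Q=U^{-2}\|R\|_{I,r,Q}$, where $Q$ ranges over the cubes of the grid of mesh $r$. We call $I$ $\cC$-admissible at scale $r$ for $(v,R)$ if $R=0$ on $I\setminus\frac12I$ and
\begin{align}
\|v\|_{I,r,\T^d}\le U&\le r^{-1/3-\sigma/2},\label{A1}\\
\max_Qm_Q&\le r^{\iota+\iota^2},\label{A2}\\
U^2r^{d-2s}\sum_Qm_Q^p&\le\cC .\label{A3}
\end{align}
We call the left side of \eqref{A3} the cost of $I$.
\end{definition}

\begin{proposition}\label{prop:it}
There is $r_0=r_0(\vartheta)>0$ with the following property. Let $\cC\ge1$, and let $I$ be $\cC$-admissible at a scale $r\le r_0$ for $(v,R)$. Then there is a smooth solution $(v',R')$ of \eqref{ER}, equal to $(v,R)$ outside $\frac34I$, such that
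\begin{equation}\label{incr}
\sup_t\|v'(t)-v(t)\|_{H^\vartheta}^2\le\cC r^\sigma .
\end{equation}
Moreover, on $I$ the stress $R'$ vanishes outside finitely many intervals $I'\subset\frac34I$ with disjoint interiors, each of which is $\cC$-admissible for $(v',R')$ at some scale $r'\le r/2$.
\end{proposition}

\subsection{Proof of Theorem~\ref{thm:main}}
\emph{Step 1.} Let $n$ be a large integer and $t_k=kn^{-7}$. Let $v^k$ be the classical solution of \eqref{euler} equal to $(1-t_k)u^{in}+t_ku^{out}$ at time $t_k$. By the local theory, on $[t_k,t_{k+1}]$ all derivatives of $v^k$ and $v^{k+1}$ are $O(1)$, and all derivatives of $v^{k+1}-v^k$ are $O(n^{-7})$. Pass from $v^k$ to $v^{k+1}$ in the middle half of this interval by \eqref{glue}. This gives a solution $(v_0,R_0)$ of \eqref{ER} with the required values at $t=0,1$.

Take $r=n^{-6}$, so that $U=n=r^{-1/6}$. The scaled norms of $v_0$ and $R_0$ are $O(1)$, and hence $m_Q=O(r^{1/3})$. Fix $n$ so large that $r\le r_0$ and \eqref{A1}, \eqref{A2} hold. Then fix $\cC$ so that \eqref{A3} holds on every interval.

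\emph{Step 2.} Apply Proposition~\ref{prop:it} to every interval, and repeat. We obtain solutions $(v_q,R_q)$ and decreasing compact sets $K_q$ with $|K_q|\le(3/4)^q$. Each $K_q$ is a finite union of admissible intervals with disjoint interiors and scales at most $2^{-q}$. Outside $K_q$ we have $R_q=0$ and $v_{q'}=v_q$ for all $q'\ge q$. By \eqref{incr}, \eqref{A3} and $m_Q\le m_Q^p$,
\[
\sup_t\|v_{q+1}-v_q\|^2_{H^\vartheta}\le\cC2^{-q\sigma},\qquad\sup_t\|R_q\|_{L^1}\le\cC2^{-2sq}.
\]
Hence $v_q$ converges in $C([0,1],H^\vartheta)$ to a weak solution $u$. It is smooth outside $\bigcap_qK_q\subset(0,1)$, and it agrees with $v_0$ near $t=0$ and $t=1$. \qed

\begin{proof}[Proof of Corollary~\ref{cor:sto}]
Choose $u^{out}$ with the same mean as the datum, but with different energy and, if $d=3$, different helicity. There are infinitely many such choices. By Theorem~\ref{thm:main}, applied twice, there is a solution $v\in C([0,\infty),H^\vartheta)$ of \eqref{euler} that starts from the datum, equals $u^{out}$ at time $1$, and is constant after time $2$. Put
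\[
u(t)=e^{\nu B(t)}\,v\Big(\int_0^te^{\nu B(t')}\,\dif t'\Big).
\]
This process is adapted. For smooth divergence-free $\psi$, the function $\langle v,\psi\rangle$ is $C^1$ in time, so the product rule shows that $u$ solves \eqref{seuler} weakly. The clock $\int_0^te^{\nu B}$ tends to infinity almost surely. When it equals $1$, we have $e^{-\nu B}u=u^{out}$.
\end{proof}

\section{Proof of Proposition~\ref{prop:it}---Step 1: Mollification and decomposition of the stress}\label{s:1}

From now on we measure length in units of $\rho$, velocity in units of $U$, and time in units of $\rho/U$. The torus then has side $1/\rho$. The interval $I$ and the cubes $Q$ have side $\eps^{-4}$. For $k\le k_0$ we have $|\partial^kv|\le\eps^{4k}$, and $|\partial^kR|\le\eps^{4k}m_Q$ on $Q$.

\subsection{Mollification and weights}
Define
\[
m(x)=r^6+\sum_Qm_Q\,e^{-\eps^4\operatorname{dist}(x,Q)},\qquad Z=m*(1+|\cdot|)^{-d-1},\qquad E=U^2\rho^{d-2s},
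\]
where the convolution is taken on $\R^d$. The function $m$ changes by a bounded factor over distances $\eps^{-4}$, and $Z$ over distances $1$. From \eqref{A1}--\eqref{A3} and $6p\ge2$ we get
\begin{equation}\label{mbd}
r^6\le m\lesssim Z\lesssim\frac{\delta_0}\mu,\qquad E\int m^p\,\dif x\lesssim\eps^{-6}\cC,\qquad E\le r^{d-2+\sigma}.
\end{equation}
Split the convolution into unit cubes. Since $2p\le1$ and $2p(d+1)=d$, the resulting sum diverges only logarithmically, so
\begin{equation}\label{Zbd}
\int Z^{2p}\,\dif x\lesssim\int m^{2p}\,\dif x\lesssim\delta_0^p\int m^p\,\dif x .
\end{equation}
The symbol of $\PP\div$ is homogeneous of degree one. The kernel of its low frequency part is therefore $O((1+|x|)^{-d-1})$. Its high frequency part is a differential operator composed with convolution by a bounded, rapidly decaying kernel. As $Z*(1+|\cdot|)^{-d-1}\lesssim Z$,
\begin{equation}\label{Pdiv}
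|\partial^kF|\lesssim Z\ \text{ for all }k\quad\Longrightarrow\quad|\partial^k\PP\div F|\lesssim Z\ \text{ for all }k .
\end{equation}

Let $F_\flat$ denote the space-time mollification of $F$ at scale $\eps^{-3}$, by a compactly supported kernel whose moments of orders $1,\dots,k_0$ vanish. On $\frac78I$, the field $v_\flat$ solves \eqref{ER} with stress $R_\flat+R^{\rm com}$, where $R^{\rm com}=v_\flat\otimes v_\flat-(v\otimes v)_\flat$. For all $k$,
\begin{equation}\label{moll}
|\partial^kv_\flat|\le C_k\eps^{3k},\qquad|\partial^kR_\flat|\le C_k\eps^{3k}m,\qquad|\partial^kR^{\rm com}|\lesssim r^{50},
\end{equation}
and
\begin{equation}\label{moll2}
|\partial^k(v-v_\flat)|\lesssim r^{50}\qquad(k\le k_0).
\end{equation}
Indeed, Taylor's formula gives \eqref{moll2} and the same bound for $v\otimes v$. This bounds $\partial^kR^{\rm com}$ for $k\le k_0$. For $k>k_0$, each of its two terms is $\lesssim\eps^{3k}$.

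Fix a cutoff $\chi(t)$ with bounded derivatives, supported in $\frac58I$ and equal to $1$ on the support of $R_\flat$.

\subsection{Shells and amplitudes}
The following lemma is proved in Appendix~\ref{a:shell}. We write $B_{300}$ for the ball of radius $300$.

\begin{lemma}\label{lem:shell}
There is a shell $\{1<c<2\}\Subset B_{300}$, foliated by the closed level sets of a smooth function $c$ without critical points, with the following properties. To each smooth $X:B_{300}\to\R^d$ that is close to the identity in a sufficiently high $C^k$ norm, one can assign a vector field $e$ and a function $H$ on $D=\{6/5<c<9/5\}$ such that, with $\varphi=c\circ X$ and $\xi=\nabla\varphi$:
\begin{enumerate}[(a)]
\item $|e|=1$, $e\cdot\xi=0$, $\div(He)=0$, and $H_+^{-1}\le H\le H_+$ for a fixed constant $H_+$.
\item Put $\sk=|\xi|^{-2}\xi\cdot(e\cdot\nabla e)$. If $X-\id$ and all its derivatives are $\lesssim\eta$, then $e\cdot\nabla e-\sk\xi$ and all its derivatives are $\lesssim\eta^M$. This includes derivatives in any parameters on which $X$ depends.
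\item The map $X\mapsto(e,H)$ is a finite composition, depending on $M$, of inversion and composition of maps, smooth pointwise operations, and fixed continuous linear operators on $C^\infty$.
\item Let $(e_0,H_0)$ correspond to $X=\id$, and fix $0\ne\beta\in C_c^\infty(7/5,8/5)$. Then the integral of $\Sigma=\beta(c)^2H_0\,e_0\otimes e_0$ is not a multiple of $\Id$.
\end{enumerate}
\end{lemma}

For a rotation $O$, let $\Sigma_O(x)=O\Sigma(O^Tx)O^T$. The traceless symmetric matrices form an irreducible representation of $SO(d)$, and $\int\Sigma$ has positive trace. By (d), finitely many of the matrices $\int\Sigma_O$ therefore span the symmetric matrices. Enlarge this finite set $\mathscr O$ of rotations so that it is invariant under left multiplication by the rotation group of the cube. Then $\sum_O\int\Sigma_O$ is a positive multiple of $\Id$. So there are linear forms $L_O$ with
\[
\Theta=\sum_{O\in\mathscr O}L_O(\Theta)\int\Sigma_O\quad\text{for all symmetric }\Theta,\qquad L_O(\Id)>0 .
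\]
A \emph{jet} is a pair $i=(x_i,O_i)$, where $x_i$ is a point of the lattice $\eps\Z^d$ in the torus and $O_i\in\mathscr O$. Put $\Sigma_i=\Sigma_{O_i}(\cdot-x_i)$.

\begin{lemma}\label{lem:amp}
There are a smooth function $\mathfrak m(x)$ and smooth functions $A_i(t)$, supported in $\operatorname{supp}\chi$, such that for all $k$
\[
|\partial^k\mathfrak m|\lesssim m,\qquad|\partial^kA_i|\lesssim(\eps^dm(x_i))^{1/2},\qquad\Big|\partial^k\Big(R_\flat-\chi^2\mathfrak m\,\Id+\sum_iA_i^2\Sigma_i\Big)\Big|\lesssim Tm .
\]
\end{lemma}

\begin{proof}
Let $\mathfrak m$ be a large constant times the mollification of $m$ at scale $1/\eps$ by a nonnegative kernel. Then $\Theta=\mathfrak m\Id-R_\flat$ satisfies $L_O(\Theta)\sim m$ and $|\partial^k\Theta|\lesssim\eps^km$. Put $\mathcal T\Theta=\sum_OL_O(\Theta)*\Sigma_O$. By the mean value theorem, $1-\mathcal T$ improves bounds of the form $|\partial^k\Theta|\lesssim\eps^km$ by a factor $\eps$.

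Let $n=\lceil1/\iota\rceil$, so that $\eps^n\le T$, and set $\Theta'=\sum_{j<n}(1-\mathcal T)^j\Theta$. Then $L_O(\Theta')\sim m$, and all derivatives of $\mathcal T\Theta'-\Theta$ are $\lesssim Tm$. Define
\[
A_i(t)=\chi(t)\big(\eps^dL_{O_i}(\Theta'(t,x_i))\big)^{1/2}.
\]
Then $\sum_iA_i^2\Sigma_i$ is a Riemann sum for $\chi^2\mathcal T\Theta'$, with a smooth compactly supported integrand. By Poisson summation, the error and its derivatives are $\lesssim\eps^nm$. Finally, $\chi^2R_\flat=R_\flat$.
\end{proof}

\subsection{The time schedule}\label{ss:sched}
Let $\mb_i$ be the smallest power of $2$ with $\mb_i\ge T^{-3}m(x_i)$. By \eqref{mbd}, $r^6\le\mb_i\le\delta_0$. By greedy colouring, we divide the jets into $\lesssim\eps^{-d}$ groups so that jets in one group have the same value $\mb$ and centres more than $600$ apart. If a group has $N$ members, then \eqref{mbd} gives
\begin{equation}\label{Nbd}
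EN\mb^p\lesssim\eps^{-d}T^{-3}E\int m^p\,\dif x\lesssim T^{-4}\cC .
\end{equation}

We introduce a fast time $\tau\in\R/\eps\Z$, which will eventually be set equal to $t$. The groups are assigned consecutive \emph{windows} of length $T$, starting at $\tau=0$. These cover less than half of the circle. The remainder is the \emph{rest interval}. On it we put $\Omega=1/\eps$. We fix a function $\chi_0(\tau)$ of average one, supported in the middle quarter of the rest interval, with $|\partial_\tau^j\chi_0|\lesssim\eps^{-j}$.

Now consider one window and identify it with $[0,T]$. Put
\[
\kappa=\delta_0^{-3}(\delta_0/\mb)^\gamma,\qquad J=(\mb\kappa)^{1/2}.
\]
Let $\lambda(\tau)$ be smooth and non-increasing, with $\lambda=\kappa$ for $\tau\le T/2$, $\lambda=1$ for $\tau\ge3T/4$, and $|\partial_\tau^j\log\lambda|\lesssim T^{-j}$. Define the following functions of $\tau$:
\begin{equation}\label{par3}
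\begin{gathered}
\Lambda=\lambda\mu,\qquad\delta=\max(\delta_0,\lambda^{-1/3}),\qquad\Omega=\Lambda^{1+5\iota}/\delta,\\
Y_*=\mb(\mu^{-1}+\delta_0^2\lambda),\qquad f=J(\lambda/\kappa)^3+Y_* .
\end{gathered}
\end{equation}
Here $\Lambda$ and $\Omega$ are the current frequencies in space and time, $Y_*$ bounds the wake, and $f$ bounds the force to be passed to the next step.

\begin{lemma}\label{lem:par}
We have $\delta_0^{-3}\le\kappa\le r^{-5/2}$ and
\begin{gather}
\delta_0J\le1,\qquad(\delta f)^2\lesssim Y_*\le2,\label{p1}\\
\delta=\delta_0,\quad f\sim J,\quad\delta_0^2J^2\le Y_*\qquad\text{for }\tau\le T/2,\label{p2}\\
\delta^2f\lesssim\Lambda^\iota\delta_0/\mu,\qquad\lambda^{-1}f^p\delta^{2p-2}\lesssim\mb^p\Lambda^{-1/3+\iota},\label{p3}\\
\kappa\mb^p\le\delta_0^{-3}r^{-(d-2)/10},\qquad\kappa^{4/3}\mb\le\delta_0^{-4}\mb^p .\label{p4}
\end{gather}
\end{lemma}

\begin{proof}
The bounds on $\kappa$ and \eqref{p4} follow from $r^6\le\mb\le\delta_0$, $6(\gamma-p)\le(d-2)/10$ and $1-4\gamma/3\ge p$. Next, $\delta_0^2J^2=(\mb/\delta_0)^{1-\gamma}\le1$. This gives $Y_*\le2$ and \eqref{p2}. Since $\delta\le\delta_0(\kappa/\lambda)^{1/3}$, we have $\delta^2J^2(\lambda/\kappa)^6\le\delta_0^2\mb\lambda$, which proves \eqref{p1}. In the same way,
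\[
\delta^2f\le\delta_0\lambda/\kappa+\delta_0/\mu+\delta_0^2 .
\]
As $\kappa^\iota\ge\mu$, we have $\lambda/\kappa\le(\lambda/\kappa)^\iota\le\Lambda^\iota/\mu$. This proves the first bound in \eqref{p3}.

For the second bound we treat the two parts of $f$ separately. The definition of $\gamma$ gives $\kappa^{2/3-p/2}=\delta_0^{2p-2}\mb^{-p/2}$. Since $3p\ge1$,
\[
\lambda^{-1}J^p(\lambda/\kappa)^{3p}\delta^{2p-2}\le\kappa^{-1}J^p\delta_0^{2p-2}=\mb^p\kappa^{-1/3}\le\mb^p(\kappa\mu)^{-1/3+\iota}\le\mb^p\Lambda^{-1/3+\iota}.
\]
Also $Y_*\le2\mb\delta\lambda/\mu$ and $\delta\ge\lambda^{-1/3}$, so
\[
\lambda^{-1}Y_*^p\delta^{2p-2}\lesssim\mb^p\mu^{-p}\lambda^{p-1}\delta^{3p-2}\le\mb^p\mu^{-p}\lambda^{-1/3}\le\mb^p\Lambda^{-1/3}.\qedhere
\]
\end{proof}

The functions in \eqref{par3} change by factors close to $1$ over times $O(T^2)$. Divide the window into \emph{blocks} of length $\sim T^2\delta$, and each block into \emph{slots} of length $\sim1/\Omega$. A block contains $\sim T^2\Lambda^{1+5\iota}\gg1$ slots. In every block, assign to each of the $N$ jets one slot in the first third and one slot in the last third, as evenly as possible. The number of jets assigned to any one slot is then
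\begin{equation}\label{nslot}
n_{\rm slot}\lesssim1+NT^{-2}\Lambda^{-1}.
\end{equation}

\section{Proof of Proposition~\ref{prop:it}---Step 2: Construction of the perturbation}\label{s:2}

When discussing a single jet we drop the index $i$, and we use Euclidean coordinates centred at $x_i$ and rotated by $O_i$.

\subsection{Profiles and pulses}
A \emph{profile} is a smooth function of $(t,\tau,x,\theta)$, where $\theta\in\R/2\pi\Z$. All our profiles are supported in $\{13/10\le c(x)\le17/10\}\subset D$. The \emph{spectrum} of a profile is the support of its Fourier coefficients in $\theta$. We write $\langle F\rangle$ for its $\theta$-average, $P_{\ne0}F=F-\langle F\rangle$, and $\partial_\theta^{-1}F$ for the mean-zero primitive of $P_{\ne0}F$. Put
\[
w=\operatorname{dist}(\theta,2\pi\Z)+\lambda^{-1},\qquad Y=\mb(\mu^{-1}+\delta_0^2/w)\le Y_* .
\]
For a weight $A$ we use four classes. The bounds are required for all $j,k,l,n\ge0$.
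\begin{align*}
F\in\cB(A):&\quad F\text{ does not depend on }\theta,\text{ and }|\partial^k\partial_\tau^jF|\lesssim A\,\Omega^j;\\
F\in\cS(A):&\quad|\partial^k\partial_\tau^j\partial_\theta^lF|\lesssim A\,\Omega^jw^{-l};\\
F\in\cL(A):&\quad|\partial^k\partial_\tau^j\partial_\theta^lF|\lesssim A\,\Omega^j\lambda^l(\lambda w)^{-n};\\
F\in\cF(A):&\quad\langle F\rangle=0,\text{ and the bound of }\cL(A)\text{ holds for all }l\in\Z .
\end{align*}
Derivatives in $(t,x)$ preserve each class. Clearly $\cF(A)\subset\cL(A)\subset\cS(A)$ and $\cL(Y_*)\subset\cS(Y)$. Weights multiply under products, and $\cL(A)\cdot\cS(A')\subset\cL(AA')$.

Fix an even $\varsigma\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$. Let $S_\lambda$ be the Fourier multiplier $\varsigma(n/\lambda)$ in $\theta$. We write $S=S_{\lambda(\tau)}$ and $\dot S=\partial_\tau S$. Note that $S$ annihilates mean-zero profiles when $\lambda=1$. The next lemma is proved in Appendix~\ref{a:prof}.

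\begin{lemma}\label{lem:prof}
Let $A$ be independent of $\theta$.
\begin{enumerate}[(a)]
\item The operators $P_{\ne0}$, $\partial_\theta^{-1}$, $S$ and $S_{2\lambda}$ preserve $\cS(Y)$. If $F\in\cL(A)$, then $\partial_\theta^{-1}F\in\cS(A/\lambda)$. If $F\in\cS(A)$ and $\langle F\rangle=0$, then $\int_0^\theta F\in\cS(Aw)$.
\item If $F\in\cS(A)$, then $(1-S)F\in\cF(A)$ and $\dot SF\in\cF(A/T)$.
\item If $F\in\cS(Y)$, then $S_{2\lambda(\tau)}\int_0^\tau F\,\dif\tau'\in\cS(TY)$.
\end{enumerate}
\end{lemma}

We next concentrate a force into the slots of a jet.

\begin{lemma}\label{lem:kick}
For each jet there are linear operators $\cK$ and $\cI$, acting in $\tau$ on functions supported in $[T/8,7T/8]$, such that
\[
F=\cK F+\partial_\tau^2\cI F .
\]
They enlarge supports by at most $CT^2$, and $\cK F$ is supported in the middle quarters of the slots of the jet. If $F\in\cF(f)$, then
\[
\cK F\in\cF(\Omega T^2\delta f),\qquad\partial_\tau\cI F\in\cF(T^2\delta f),\qquad\cI F\in\cF(T^4\delta^2f).
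\]
\end{lemma}

\begin{proof}
By a partition of unity at scale $T^2\delta$, we may assume that $F$ is supported in the double of one block. Let $\tau_1,\tau_2$ be the centres of the two slots of the jet in this block, so that $\tau_2-\tau_1\sim T^2\delta$. Let $\varrho_a$ be a bump of integral one, even about $\tau_a$ and supported in the middle quarter of the slot. Let $l_a$ be the affine function with $l_a(\tau_a)=1$ that vanishes at the other centre. Put $\cK F=\sum_{a=1,2}\varrho_a\int l_aF\,\dif\tau$.

Then $F-\cK F$ has vanishing moments of orders $0$ and $1$. It therefore has a second primitive $\cI F$ supported in the doubled block. On that interval all weights are comparable to their values at its centre, and the bounds follow by integration.
\end{proof}

\subsection{The principal part}
Let $X(t,\tau,x)$ be a map with
\begin{equation}\label{Xbd}
X-\id\in\cB(T^{1/2}),\qquad\partial_\tau X\in\cB(T^{-1/2}).
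\end{equation}
Let $\varphi,\xi,e,H,\sk$ be given by Lemma~\ref{lem:shell}. By part (c) of that lemma, they lie in $\cB(1)$ and their $\tau$-derivatives lie in $\cB(T^{-1/2})$. By part (b), $e\cdot\nabla e\approx\sk\xi$.

Profiles will be evaluated at $\theta=\mu\varphi$, so the gradient acts on them as $\tn=\nabla+\mu\xi\partial_\theta$. On mean-zero profiles,
\[
\tn\cdot\tn=|\xi|^2(\mu\partial_\theta)^2(1+\mathcal D),\qquad\mathcal D=|\xi|^{-2}\big[(\mu\partial_\theta)^{-1}(2\xi\cdot\nabla+\div\xi)+(\mu\partial_\theta)^{-2}\Delta\big].
\]
Define an approximate Leray projection by
\[
\Pi u=u-\tn\sum_{j<M}(-\mathcal D)^j|\xi|^{-2}(\mu\partial_\theta)^{-2}\,\tn\cdot u .
\]
Then $\tn\cdot\Pi u\approx0$ for all profiles below, and
\begin{equation}\label{Pi}
\Pi u=u-\frac{\xi\cdot u}{|\xi|^2}\,\xi+\sum_{j\ge1}(\mu\partial_\theta)^{-j}P_ju .
\end{equation}
The sum is finite, and the $P_j$ are differential operators in $x$ whose coefficients are smooth functions of $\xi$ and its derivatives. Thus $\Pi$ preserves $\cS(Y)$ and $\cF(A)$, and it does not enlarge supports or spectra.

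Fix a real Schwartz function $g$ with $\int g^2=2\pi$, whose Fourier transform vanishes on $[-3H_+,3H_+]$. Fix $\psi\in C_c^\infty(\frac14,\frac12)$ with $\int\psi^2=1$. The principal profile is
\begin{equation}\label{u0}
u_0=a\,\beta(\varphi)\sum_{n\in\Z}g\Big(\frac{\kappa(\theta+2\pi n)}H\Big)\,e,\qquad a=A_i(t)\Big(\frac{\kappa\eps}T\Big)^{1/2}\psi(\tau/T).
\end{equation}
It vanishes for $\tau\ge T/2$, and its spectrum lies in $\{|n|>3\kappa\}$. We have $A_i^2\lesssim T^3\mb$ and $\xi\cdot u_0=0$. With \eqref{Pi} this gives
\begin{equation}\label{u0bd}
u_0\in\cF(TJ),\qquad\partial_\tau u_0\in\cF(J),\qquad\Pi u_0-u_0\in\cF\big(J/(\kappa\mu)\big).
\end{equation}
Products of different terms of the sum in \eqref{u0} are smaller than any power of $1/\kappa$. Up to such relative errors,
\begin{equation}\label{u0mean}
\langle u_0\otimes u_0\rangle=A_i^2\,\frac\eps T\,\psi^2(\tau/T)\,\beta(\varphi)^2H\,e\otimes e .
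\end{equation}

If $\langle y\rangle=0$ and $\tn\cdot y=0$, then $\mu\xi\cdot y=-\partial_\theta^{-1}\div y$. In that case $y\cdot\tn y'$ equals
\[
\sB(y,y')=y\cdot\nabla y'-(\partial_\theta^{-1}\div y)\,\partial_\theta y' .
\]
The following cancellation is the reason for using geodesics.

\begin{lemma}\label{lem:cancel}
Let $\varpi=\mu^{-1}\partial_\theta^{-1}(\sk|u_0|^2)$. Then $\varpi\in\cS(\mb/\mu)$ and
\[
P_{\ne0}\,\sB(u_0,u_0)\approx\tn\varpi-\nabla\varpi .
\]
\end{lemma}

\begin{proof}
The bound follows from Lemma~\ref{lem:prof}(a) and $J^2=\mb\kappa$. For the identity it suffices to consider one term $u=a\beta g(\mathsf s)e$ of \eqref{u0}, where $\mathsf s=\kappa(\theta+2\pi n)/H$. Put $\mathsf j=e\cdot\nabla H/H=-\div e$. Since $e\cdot\nabla\beta(\varphi)=0$,
\[
\div u=-a\beta\,\mathsf j\,(\mathsf sg)',\qquad\partial_\theta^{-1}\div u=-a\beta\,\mathsf j\,\frac H\kappa\,\mathsf sg .
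\]
The second formula is valid after periodization, because $\int\mathsf sg=0$. Hence
\[
\sB(u,u)=a^2\beta^2\big(g^2\,e\cdot\nabla e-\mathsf j\,\mathsf sgg'e\big)+a^2\beta^2\,\mathsf j\,\mathsf sgg'e=|u|^2\,e\cdot\nabla e\approx\sk|u|^2\xi .
\]
Finally, $P_{\ne0}(\sk|u_0|^2)\,\xi=\mu\xi\partial_\theta\varpi$.
\end{proof}

\subsection{The equations for the correctors}
The unknown is a family $\bU=(z,(X,u_1,h)_i)$. The temporal corrector $z(t,\tau,x)$ is periodic in $\tau$, divergence-free, and of mean zero both in $\tau$ and in $x$. For each jet, $X$ is a map as above, and $u_1,h$ are mean-zero profiles supported in $T/8\le\tau\le7T/8$. The wake $u_1$ has spectrum in $\{|n|<\kappa\}$. Put
\[
u_2=\partial_\tau h,\qquad y_j=\Pi u_j,\qquad y=y_0+y_1+y_2,\qquad\hat y=y_1|_{\theta=0},\qquad\bar v=v_\flat+z,\qquad b=\bar v+\hat y .
\]
The phase will be transported by $b$, so that the sheets move with their own wake. Define
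\begin{align*}
\sB_{jk}&=\sB(y_j,y_k)\quad(j=0,2),\qquad\sB_{1k}=(y_1-\hat y)\cdot\nabla y_k-\Big(\int_0^\theta\div y_1\Big)\partial_\theta y_k,\\
\sN&=P_{\ne0}\Big(\sum_{j,k=0}^2\sB_{jk}-\sB(u_0,u_0)\Big)-\nabla\varpi,\\
\sL u&=\partial_tu+b\cdot\nabla u+(\nabla b)^T(u-\Pi u)+\Pi u\cdot\nabla\bar v,
\end{align*}
where $((\nabla b)^Tu)_l=\sum_j(\partial_lb_j)u_j$ in components. Further, let
\begin{align*}
G&=\sL u_1+\sN,\qquad F=(1-S)G-\dot S\int_0^\tau G\,\dif\tau'+\partial_\tau u_0+\sL(u_0+u_2),\\
\cG&=R_\flat-\chi^2\mathfrak m\,\Id+\sum_i\langle y\otimes y\rangle_i+v_\flat\otimes z+z\otimes v_\flat+z\otimes z .
\end{align*}
The contribution of each jet is extended by zero outside its window and its shell. Let $\overline\cG$ be the $\tau$-average of $\cG$, and let $\partial_\tau^{-1}$ denote the periodic primitive of mean zero. We define $\Phi(\bU)=(z^+,(X^+,u_1^+,h^+)_i)$ by
\begin{equation}\label{Phi}
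\begin{aligned}
z^+&=-\partial_\tau^{-1}\big[\partial_tz+\PP\div(\cG-\chi_0\overline\cG)\big],&\qquad u_1^+&=-S\int_0^\tau G\,\dif\tau',\\
X^+&=\id-\int_0^\tau(\partial_tX+b\cdot\nabla X)\,\dif\tau',&\qquad h^+&=-\cI F .
\end{aligned}
\end{equation}

We say that $\bU$ has \emph{size $\eta$} if
\begin{gather*}
z\in\cB(\eta Z),\qquad X-\id\in\cB(\eta T^{1/2}),\qquad\partial_\tau X\in\cB(\eta T^{-1/2}),\\
u_1\in\cS(\eta Y),\qquad h\in\cF(\eta T^2\delta^2f),\qquad\partial_\tau h\in\cF(\eta\delta f).
\end{gather*}
The size of a difference $\bU-\bU'$ is defined in the same way, with $X-X'$ in place of $X-\id$.

\begin{proposition}\label{prop:contr}
If $\bU$ has size $1$, then $\Phi(\bU)$ has size $\eps$, and
\begin{equation}\label{extra}
X^+-\id\in\cB(T),\qquad\partial_\tau X^+\in\cB(1),\qquad\langle y\otimes y\rangle-\langle u_0\otimes u_0\rangle\in\cB(Tm).
\end{equation}
If $\bU,\bU'$ have size $1$ and $\bU-\bU'$ has size $\eta$, then $\Phi(\bU)-\Phi(\bU')$ has size $\eps\eta$.
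\end{proposition}

\begin{proof}
By \eqref{Pi} and \eqref{u0bd}, we have $y_0,\partial_\tau y_0\in\cF(J)$, $y_1\in\cS(Y)$ and $y_2\in\cF(\delta f)$. In windows, $\Omega\ge\mu\ge1/(\eps T)$.

\emph{Step 1: the phase.} Since $Y_*\le2$, we have $b\in\cB(1)$. This gives the bounds on $X^+$. It also shows that $\sL$ preserves $\cS(Y)$ and every $\cF(A)$.

\emph{Step 2: the wake.} By Lemma~\ref{lem:prof}(a), $\int_0^\theta\div y_1\in\cS(Y_*w)$. The factor $w$ compensates for the derivative $\partial_\theta$ in $\sB_{1k}$. Using \eqref{p1} and \eqref{u0bd}, we find
\begin{gather*}
\sB_{11}\in\cS(Y),\qquad\sB_{12},\sB_{21}\in\cL(\delta fY_*)\subset\cL(Y_*),\qquad\sB_{22}\in\cL(\delta^2f^2)\subset\cL(Y_*),\\
\sB_{00}-\sB(u_0,u_0)\in\cL\big(J^2/(\kappa\mu)\big)=\cL(\mb/\mu).
\end{gather*}
Together with $\sL u_1$ and $\nabla\varpi$, these terms contribute an element of $\cS(Y)$ to $G$.

The remaining terms vanish for $\tau\ge T/2$, so \eqref{p2} applies to them. They satisfy $\sB_{01},\sB_{10},\sB_{02},\sB_{20}\in\cL(J)$. Hence
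\begin{equation}\label{Gbd}
G\in\cS(f).
\end{equation}
The spectra of $\sB_{01}$ and $\sB_{10}$ lie in $\{|n|>2\kappa\}$, so these terms are annihilated by $S_{2\lambda}$ for every $\lambda\le\kappa$. For the other two, write $y_2=\partial_\tau(\Pi h)-(\partial_\tau\Pi)h$. Then
\[
\sB_{02}+\sB_{20}=\partial_\tau G'+G'',\qquad G'=\sB(y_0,\Pi h)+\sB(\Pi h,y_0).
\]
In $G''$ the $\tau$-derivative falls on $y_0$ or on the coefficients of $\Pi$, and it costs at most $1/T$. Since $h\in\cF(T^2\delta_0^2J)$ there, \eqref{p2} gives $G'\in\cL(T^2Y_*)$ and $G''\in\cL(TY_*)$. Lemma~\ref{lem:prof}(a),(c) now yields
\begin{equation}\label{intG}
S_{2\lambda}\int_0^\tau G\,\dif\tau'\in\cS(TY).
\end{equation}
As $S=SS_{2\lambda}$, we obtain $u_1^+\in\cS(TY)$.

\emph{Step 3: the fine corrector.} We have $\dot S=\dot SS_{2\lambda}$. By \eqref{Gbd}, \eqref{intG}, Lemma~\ref{lem:prof}(b) and \eqref{u0bd},
\begin{equation}\label{Fbd}
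F\in\cF(f).
\end{equation}
By Lemma~\ref{lem:kick}, $h^+$ has size $T^2$.

\emph{Step 4: the temporal corrector.} We have $\langle y_0\otimes y_1\rangle=0$, because the spectra are disjoint. The product $y_0\otimes y_2$ lies in $\cL(\delta_0J^2)$, so its mean is $\lesssim\delta_0\mb$. All other terms of $y\otimes y-u_0\otimes u_0$ lie in $\cS(Y)$, as in Step 2, and $\langle Y\rangle\lesssim\mb/\mu$. Since $\delta_0\mb\le\mb/\mu\lesssim Tm$, this completes the proof of \eqref{extra}.

Each point lies in $\lesssim\eps^{-d}$ shells. By \eqref{u0mean} and Lemma~\ref{lem:amp}, it follows that $\int|\partial^k\cG|\,\dif\tau\lesssim\eps Z$. Moreover, $\cG-\chi_0\overline\cG$ lies in $\cB(Z/T)$ in windows and in $\cB(Z)$ in the rest interval. In both cases it lies in $\cB(\eps\Omega Z)$. Now \eqref{Pdiv} gives $z^+\in\cB(\eps Z)$. As $T^{1/2}\le\eps$, we have shown that $\Phi(\bU)$ has size $\eps$.

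\emph{Step 5: differences.} Every term above is multilinear in the following factors and their derivatives: the unknowns $z,X,u_1,h$, the profile $u_0$, and coefficients determined by $X$. The difference $\Phi(\bU)-\Phi(\bU')$ is thus a sum of the same terms with one factor replaced by its difference.

By Lemma~\ref{lem:shell}(c) and the mean value theorem, differences of coefficients lie in $\cB(\eta T^{1/2})$, and their $\tau$-derivatives lie in $\cB(\eta T^{-1/2})$. Differentiating \eqref{u0} in $H$ replaces $g(\mathsf s)$ by $-\mathsf sg'(\mathsf s)/H$, which has the same spectral gap. So the differences of the three profiles in \eqref{u0bd} obey the same bounds with an extra factor $\eta$. For the third one we use $\Pi u_0-u_0=\sum_{j\ge1}(\mu\partial_\theta)^{-j}P_ju_0$, which holds for every $X$. The spectral conditions are linear. Steps 1--4 therefore apply to each term, with an extra factor $\eta$.
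\end{proof}

Start from $z=u_1=h=0$ and $X=\id$, and let $\bU$ be the $M$-th iterate of $\Phi$. We have $u_1^+=0$ for $\tau\ge3T/4$. By induction, the profiles of the $n$-th iterate are supported within distance $CnT^2$ of $[T/4,3T/4]$, so the iteration is well defined. Also by induction, $z$ and all profiles vanish for $t\notin\operatorname{supp}\chi$.

Each application of $\Phi$ loses finitely many derivatives. This is harmless, because the classes control derivatives of all orders and we iterate only finitely often. Proposition~\ref{prop:contr} shows that $\bU$ has size $1$, that $X-\id\in\cB(T)$ and $\partial_\tau X\in\cB(1)$, and that
\begin{equation}\label{fix}
\Phi(\bU)-\bU\ \text{ has size }\eps^M .
\end{equation}

\subsection{Definition of the new velocity and stress}\label{ss:new}
Let $\tilde\partial_t=\partial_t+\partial_\tau+\mu(\partial_t\varphi+\partial_\tau\varphi)\partial_\theta$.

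\begin{lemma}\label{lem:eq}
For each jet there is a scalar profile $\mathsf q$ such that
\[
\tilde\partial_ty+\tn\cdot\big(\bar v\otimes y+y\otimes\bar v+y\otimes y-\langle y\otimes y\rangle\big)+\tn\mathsf q\approx\cK F .
\]
\end{lemma}

\begin{proof}
Put $D_b=\partial_t+\partial_\tau+b\cdot\nabla$. By \eqref{fix}, $D_b\varphi\approx0$, and so $\tilde\partial_t+b\cdot\tn\approx D_b$. Since $\tn\cdot y_j\approx0$, the left side without $\tn\mathsf q$ is
\[
\approx D_by+y\cdot\nabla\bar v+P_{\ne0}\big((y-\hat y)\cdot\tn y\big)\approx D_by+y\cdot\nabla\bar v+P_{\ne0}\sum_{j,k}\sB_{jk}.
\]
Here we used $\mu\xi\cdot(y_1-\hat y)\approx-\int_0^\theta\div y_1$.

Write $u=u_0+u_1+u_2$ and $y=u-\tn\mathsf q'$. From $D_b\xi\approx-(\nabla b)^T\xi$ we get $D_b\tn\mathsf q'\approx\tn D_b\mathsf q'-(\nabla b)^T\tn\mathsf q'$. Together with Lemma~\ref{lem:cancel}, this shows that the expression above is $\approx\partial_\tau u+\sL u+\sN$, up to a term in the range of $\tn$. Finally, \eqref{fix} gives
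\[
\partial_\tau u_1\approx-SG-\dot S\int_0^\tau G\,\dif\tau',\qquad\partial_\tau u_2\approx\cK F-F .
\]
By the definitions of $G$ and $F$, it follows that $\partial_\tau u+\sL u+\sN\approx\cK F$.
\end{proof}

For a mean-zero vector profile $\mathsf f$, put
\[
\cR_0\mathsf f=(\mu\partial_\theta)^{-1}\Big(\frac{\mathsf f\otimes\xi+\xi\otimes\mathsf f}{|\xi|^2}-\frac{\mathsf f\cdot\xi}{|\xi|^4}\,\xi\otimes\xi\Big),\qquad\widetilde\cR\mathsf f=\cR_0\sum_{j<M}(-\div\cR_0)^j\mathsf f .
\]
Then $\tn\cdot\cR_0\mathsf f=\mathsf f+\div\cR_0\mathsf f$, and therefore $\tn\cdot\widetilde\cR\mathsf f\approx\mathsf f$. By \eqref{Fbd} and Lemma~\ref{lem:kick},
\begin{equation}\label{Rbd}
\widetilde\cR\cK F\in\cF(\Omega\delta f/\Lambda).
\end{equation}

Let $[\,\cdot\,]$ denote evaluation at $\tau=t$ and $\theta=\mu\varphi$. Define
\[
W=[z]+\sum_i[y]_i,\qquad\tilde v=v_\flat+\PP W,\qquad\tilde R=[\chi_0\overline\cG]+\sum_i[\widetilde\cR\cK F]_i .
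\]
The divergence of $W$ is negligible. So is its mean, because $[y]\approx\div[\widetilde\cR y]$. Hence $\PP W\approx W$.

Different jets have disjoint supports in space-time. Adding the equation for $v_\flat$, the equation for $z$ from \eqref{Phi} and \eqref{fix}, and Lemma~\ref{lem:eq}, we obtain on $\frac78I$
\begin{equation}\label{tilde}
\partial_t\tilde v+\div(\tilde v\otimes\tilde v)+\nabla\tilde\sP=\div\tilde R+\mathfrak e,\qquad\mathfrak e\approx\div R^{\rm com}.
\end{equation}
The force $\mathfrak e$ has mean zero. We now fix $M=M(\vartheta)$ so large that, with \eqref{moll},
\begin{equation}\label{ebd}
|\partial^k\mathfrak e|+|\partial^k(\PP W-W)|\lesssim r^{50}\qquad(k\le k_0+5).
\end{equation}

\section{Proof of Proposition~\ref{prop:it}---Step 3: Gluing and inductive estimates}\label{s:3}

\subsection{The new intervals and gluing}
Choose an interval $I^*$ with endpoints in $\eps\Z$ and $\frac23I\subset I^*\subset\frac34I$. The intervals $I'$ are the slots and the rest intervals contained in $I^*$. To each of them we assign a length $\ell$ and the velocity $V=\ell/|I'|$:
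\[
\text{rest interval: }\ \ell=1,\quad V\sim1/\eps;\qquad\text{slot: }\ \ell=1/\lceil\Lambda\rceil,\quad V\sim\Lambda^{5\iota}/\delta .
\]
The functions \eqref{par3} are evaluated at the centre of the slot. In the original units, the new parameters are $r'=\rho\ell$ and $U'=UV$. We have $r^4\le r'\le r/2$. Since $r/r'=\eps^{-4}/\ell$ and $1/\delta\le\Lambda^{1/3}$, in both cases $V\le(r/r')^{1/3+\sigma/2}$. This proves the second inequality in \eqref{A1} for $I'$.

On a slot, each space derivative of an evaluated profile costs $\lesssim\Lambda$. Each time derivative costs $\lesssim\Omega$, because $\partial_\tau\varphi\in\cB(1)$ and $\Lambda\le\Omega$. By \eqref{p1} and \eqref{p2}, $|y|\lesssim1/\delta$. On a rest interval, $W=[z]$. Now pass to the \emph{local units} of $I'$, in which $\ell=|I'|=V=1$. In these units, all derivatives of $\tilde v$ up to order $k_0+5$ are $\lesssim\Lambda^{-5\iota}$ on a slot and $\lesssim\eps$ on a rest interval. In particular, they are at most $1/2$. The bound \eqref{ebd} remains valid.

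The stress $\tilde R$ vanishes on $I'\setminus\frac14I'$. On each component of this set, let $\hat v$ be the classical solution of \eqref{euler} that equals $\tilde v$ at the corresponding endpoint of $I'$. The difference $\omega=\hat v-\tilde v$ solves
\[
\partial_t\omega+\PP(\tilde v\cdot\nabla\omega+\omega\cdot\nabla\tilde v+\omega\cdot\nabla\omega)=-\PP\mathfrak e .
\]
In local units the torus has side at most $r^{-4}$, so the derivatives in \eqref{ebd} have $L^2$ norms $\lesssim r^{44}$. The standard energy estimate in $H^{k_0+4}$ shows that $\hat v$ exists on the whole component and that $\|\omega\|_{H^{k_0+4}}\lesssim r^{44}$. Its constants do not depend on the size of the torus. Using the equation for time derivatives, and then Sobolev embedding, we get
\begin{equation}\label{ombd}
|\partial^k(\hat v-\tilde v)|\lesssim r^{44}\qquad(k\le k_0).
\end{equation}
At the two endpoints of $I^*$ we take $\hat v=v$ instead. There $R=0$ and $\tilde v=v_\flat$, so \eqref{ombd} follows from \eqref{moll2}.

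Let $\zeta$ be a cutoff equal to $0$ near $\frac14I'$ and to $1$ on $I'\setminus\frac12I'$. On $I'$, put
\[
v'=(1-\zeta)\tilde v+\zeta\hat v,\qquad R'=\tilde R+R^{\rm glue},
\]
with $R^{\rm glue}$ from \eqref{glue}. Outside $I^*$, put $(v',R')=(v,R)$. This is a smooth solution of \eqref{ER}. It satisfies $R'=0$ on $I'\setminus\frac12I'$, and \eqref{A1} holds on $I'$.

\subsection{Estimates on the stress}
We verify \eqref{A2} and \eqref{A3} on $I'$. Both are subadditive in the stress, so we treat $R^{\rm glue}$ and $\tilde R$ separately. We write $m'_{Q'}$ for the contribution of either one on a cube $Q'$ of side $\ell$. Its cost is $EV^2\ell^{d-2s}\sum_{Q'}(m'_{Q'})^p$, and the bound required in \eqref{A2} is
\begin{equation}\label{cap}
(r')^{\iota+\iota^2}=(\eps^4\ell)^{\iota+\iota^2}\,\delta_0/\mu .
\end{equation}

\emph{The gluing stress.} By \eqref{glue}, \eqref{ebd} and \eqref{ombd}, $m'_{Q'}\lesssim r^{40}$. No derivative is lost here. Since $(U')^2(r')^{-2s}\le(r')^{-2}\le r^{-8}$, the cost is $\lesssim r^{40/3-8}\le r^5$.

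\emph{Rest intervals.} The terms of $\cG$ that are linear in $z$ have $\tau$-average zero. By \eqref{u0mean} and $X-\id\in\cB(T)$, the $\tau$-average of $\langle u_0\otimes u_0\rangle_i$ differs from $A_i^2\Sigma_i$ by $\lesssim T\eps^dm$, with all derivatives. Lemma~\ref{lem:amp} and \eqref{extra} therefore give
\[
m'_{Q'}\lesssim\sup_{Q'}(Tm+Z^2)\lesssim T\delta_0/\mu .
\]
This is smaller than \eqref{cap} by a power of $r$. By \eqref{mbd} and \eqref{Zbd}, the cost is
\[
\lesssim E\eps^{-2}(T^p+\delta_0^p)\int m^p\,\dif x\lesssim\eps^{-8}T^{1/3}\cC .
\]

\emph{Slots.} Only the $n_{\rm slot}$ jets assigned to $I'$ contribute to $\tilde R$. On $I'\times Q'$, the function $\lambda w(\mu\varphi)$ varies by a factor $\lesssim1$. Since $\Omega/\Lambda\sim V$, \eqref{Rbd} gives, on cubes that meet the support of one of these jets,
\[
m'_{Q'}\lesssim\frac{\delta f}V\big(\lambda w(\mu\varphi)\big)^{-6}\lesssim\Lambda^{-5\iota}\delta^2f\,\big(\lambda w(\mu\varphi)\big)^{-6}.
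\]
By \eqref{p3} this is $\lesssim\Lambda^{-4\iota}\delta_0/\mu$, whereas \eqref{cap} is at least $\Lambda^{-2\iota}\delta_0/\mu$. This proves \eqref{A2}.

By the coarea formula, every nonnegative periodic function $\Xi$ satisfies
\begin{equation}\label{coarea}
\int_D\Xi(\mu\varphi)\,\dif x\lesssim\langle\Xi\rangle .
\end{equation}
As $6p\ge2$, we have $\langle(\lambda w)^{-6p}\rangle\lesssim1/\lambda$. By \eqref{p3} and $2s=\frac43-2\sigma$, the cost is
\[
\lesssim E\,n_{\rm slot}\,V^2\Lambda^{2s}\lambda^{-1}(\delta^2f)^p\lesssim E\,n_{\rm slot}\,\Lambda^{2s+10\iota}\lambda^{-1}f^p\delta^{2p-2}\lesssim E\,n_{\rm slot}\,\mb^p\Lambda^{1-2\sigma+11\iota}.
\]
Insert \eqref{nslot} and use $\mu\le\Lambda\le\kappa\mu$. By \eqref{mbd}, \eqref{p4} and \eqref{Nbd}, the cost is
\[
\lesssim E\mu\kappa\mb^p+T^{-2}\mu^{-2\sigma+11\iota}EN\mb^p\lesssim r^{\sigma-4\iota}+\mu^{-2\sigma+17\iota}\cC .
\]

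In all three cases the cost is $\lesssim r^{c_0}\cC$ for some $c_0=c_0(\vartheta)>0$. This proves \eqref{A3} for small $r_0$.

\subsection{Estimates on the velocity increment}
The profile $y$ is bounded pointwise by a sum of three weights, coming from $\cF(J)$ (only while $\lambda=\kappa$), from $\cS(Y)$ and from $\cF(\delta f)$. By \eqref{p1}, the square of each weight has $\theta$-average $\lesssim\mb$. So \eqref{coarea} gives, at each time in a window,
\[
\Big\|\sum_i[y]_i\Big\|_{L^2}^2\lesssim N\mb,\qquad\Big\|\sum_i[y]_i\Big\|_{H^1}^2\lesssim N\mb(\kappa\mu)^2 .
\]
By interpolation and \eqref{p4}, the square of the $H^{2/3}$ norm is $\lesssim\mu^2\delta_0^{-4}N\mb^p$. Also $\|[z]\|_{H^1}^2\lesssim\int Z^2\lesssim\int m^p$.

Returning to the original units multiplies the square of the $H^\vartheta$ norm by at most $U^2\rho^{d-2\vartheta}=E\rho^{2\sigma}$. By \eqref{mbd} and \eqref{Nbd}, in these units
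\[
\|W\|_{H^\vartheta}^2\lesssim\rho^{2\sigma}\mu^2\delta_0^{-4}T^{-4}\cC\le r^{2\sigma-5\iota}\cC .
\]
Finally, by \eqref{moll2}, \eqref{ebd} and \eqref{ombd}, the spatial $C^1$ norm of $v'-v-W$ is $\lesssim r^{44}U'/r'\le r^{30}$. This proves \eqref{incr} and completes the proof of Proposition~\ref{prop:it}. \qed

\section{Proof of energy conservation for Sobolev exponent at least $(d+2)/6$}\label{s:rigid}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Let $u_\ell$ be the spatial mollification of $u$ at scale $\ell$. The commutator identity of \cite{CET94} gives
\[
\Big|\frac{\dif}{\dif t}\|u_\ell\|_{L^2}^2\Big|=2\Big|\int\big((u\otimes u)_\ell-u_\ell\otimes u_\ell\big):\nabla u_\ell\,\dif x\Big|\le\frac C\ell\sup_{|h|\le\ell}\|u(\cdot+h)-u\|_{L^3}^3 .
\]
Since $H^{d/6}\subset L^3$, for $|h|\le\ell$ we have
\[
\ell^{-2/3}\|u(\cdot+h)-u\|_{L^3}^2\le C\sum_{n\ne0}|n|^{(d+2)/3}|\hat u(n)|^2\min(1,\ell|n|)^{4/3}.
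\]
The right side is bounded uniformly in $t$, and it tends to zero with $\ell$ for each $t$. Integrate in time and use dominated convergence.
\end{proof}

\appendix

\section{Geodesic shells}\label{a:shell}

\begin{proof}[Proof of Lemma~\ref{lem:shell}]
For $d=2$, take $c=(10^{-4}x_1^2+x_2^2)^{1/2}$, and define $e,H$ by $He=\nabla^\perp\varphi$ and $|e|=1$. Then $e\cdot\nabla e$ is orthogonal to $e$, hence parallel to $\xi$. So (a)--(c) hold. By the coarea formula, $\int\Sigma=\int\beta(c)^2\oint e_0\otimes e_0\,\dif l\,\dif c$. On each ellipse, the integral of the squared second component of $e_0$ is at most $4c$, while the length is at least $400c$. This gives (d).

Now let $d=3$, and let $c$ be the distance to the horizontal circle of radius $100$. Each level set is a torus with metric $c^2\dif\alpha_1^2+\varrho^2\dif\phi^2$, where $\varrho=100+c\cos\alpha_1$. For $0<j<100-c$, the torus is foliated by unit speed geodesics with Clairaut constant $j$:
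\[
\varrho^2\dot\phi=j,\qquad c\,\dot\alpha_1=\sqrt{1-j^2/\varrho^2},\qquad\frac{\dif\phi}{\dif\alpha_1}=\Gamma(\alpha_1):=\frac{cj}{\varrho\sqrt{\varrho^2-j^2}} .
\]
The average of $\Gamma$ has positive derivative in $j$, and it ranges from $0$ to $\infty$. So it equals $\sqrt2$ for a unique $j=j(c)$, which is smooth in $c$. Put $\alpha_2=\phi-\int_0^{\alpha_1}(\Gamma-\sqrt2)$. In the angles $\alpha=(\alpha_1,\alpha_2)$, these geodesics are the level curves of $\zeta_0=\sqrt2\alpha_1-\alpha_2$.

Given $X$, use $(c,\alpha)\circ X$ as coordinates, and let $\mathsf G(c,\alpha)$ be the metric induced on the level sets of $\varphi$. The geodesic curvature of the level curves of a function $\zeta$ is $\pm(\det\mathsf G)^{-1/2}\mathcal M(\mathsf G,\zeta)$, where
\[
\mathcal M(\mathsf G,\zeta)=\sum_{k,l}\partial_{\alpha_k}\Big(\sqrt{\det\mathsf G}\;\frac{\mathsf G^{kl}\partial_{\alpha_l}\zeta}{|\dif\zeta|_{\mathsf G}}\Big).
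\]
This expression has mean zero in $\alpha$. It vanishes at $(\mathsf G_0,\zeta_0)$, where $\mathsf G_0$ corresponds to $X=\id$. Its linearization in $\zeta$ at that point is in divergence form. The coefficient matrix is positive semidefinite, has rank one, and annihilates $\dif\zeta_0$. The linearization is therefore
\[
\mathcal A=\partial_*\,\mathsf a\,\partial_*,\qquad\partial_*=\partial_{\alpha_1}+\sqrt2\,\partial_{\alpha_2},\qquad\mathsf a(c,\alpha)>0 .
\]
Since $|n_1+\sqrt2n_2|\ge1/(3|n|)$ for $0\ne n\in\Z^2$, the operator $\partial_*$ is invertible on smooth functions of mean zero. A right inverse of $\mathcal A$ on such functions is $\mathcal A^{-1}F=\partial_*^{-1}\big(\mathsf a^{-1}(\partial_*^{-1}F+C_F)\big)$, where the constant $C_F$ is chosen so that the argument has mean zero.

Set $\zeta_{n+1}=\zeta_n-\mathcal A^{-1}\mathcal M(\mathsf G,\zeta_n)$. Suppose that $X-\id$ is $\lesssim\eta$ with all derivatives. Then so are $\mathsf G-\mathsf G_0$ and $\zeta_n-\zeta_0$. The linearization between $\zeta_n$ and $\zeta_{n+1}$ thus differs from $\mathcal A$ by an operator with coefficients $\lesssim\eta$. By induction, $\mathcal M(\mathsf G,\zeta_n)$ is $\lesssim\eta^{n+1}$ with all derivatives.

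Regard $\zeta_M$ as a multivalued function of $x$. Its gradient is single-valued, because the slope $\sqrt2$ does not depend on $c$. Define $e,H$ by $He=\nabla\varphi\times\nabla\zeta_M$ and $|e|=1$. Then (a) and (c) are clear. The tangential part of $e\cdot\nabla e$ is the geodesic curvature vector, so (b) holds.

Finally, $\sqrt2\le\max\Gamma\le c/\sqrt{(100-c)^2-j^2}$ gives $(100-c)^2-j^2\le2$. Hence $\varrho^2-j^2\le802$. The square of the vertical component of $e_0$ is then at most $c^2\dot\alpha_1^2\le802/98^2<1/3$. This gives (d).
\end{proof}

\section{Estimates for profiles}\label{a:prof}

\begin{proof}[Proof of Lemma~\ref{lem:prof}]
Let $\mathsf m$ be a smooth function on $\R$ that is integrable together with all its derivatives. By Poisson summation, the multiplier $\mathsf m(n/\lambda)$ has a kernel bounded by $C_N\lambda(\lambda w)^{-N}$ for every $N$. Since $w(\theta)\le w(\theta-\theta')\,\lambda w(\theta')$, convolution with such a kernel preserves pointwise bounds by multiples of $w^{-l}$, $l\ge0$. A $\tau$-derivative of $S$ or $S_{2\lambda}$ is a multiplier of this kind, with symbol supported away from zero, times a factor $\lesssim1/T\le\Omega$. In (c), a $\tau$-derivative that falls on the integral is harmless because $1\le T\Omega$. It is therefore enough to check $\theta$-derivatives.

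(a) The statements on $S$ and $S_{2\lambda}$ follow from the kernel bound. The others follow by integration, using $\langle Y\rangle\lesssim\min_\theta Y$, $\langle(\lambda w)^{-2}\rangle\lesssim1/\lambda$ and $w\le5$.

(b) Let $l\in\Z$ and $j\ge\max(l+2,0)$. Then $\partial_\theta^l(1-S)F$ is $\lambda^{l-j}$ times a multiplier of the above kind applied to $\partial_\theta^jF$. Hence it is $\lesssim A\lambda^l(\lambda w)^{-j}$, and $j$ can be taken arbitrarily large. The same argument applies to $\dot S$.

(c) Fix $\tau'\le\tau$, so that $\lambda(\tau')\ge\lambda:=\lambda(\tau)$. Split $F(\tau')$ by a smooth cutoff that equals $1$ for $|\theta|\le1/\lambda$ and $0$ for $|\theta|\ge2/\lambda$. The outer part satisfies the bounds of $\cS(Y)$ with the weights at time $\tau$, and $S_{2\lambda}$ preserves them. The inner part has $L^1$ norm
\[
\lesssim\mb\big((\mu\lambda)^{-1}+\delta_0^2\log\kappa\big)\lesssim Y_*(\tau)/\lambda .
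\]
Its image under $S_{2\lambda}$ therefore satisfies the bounds of $\cL(Y_*)\subset\cS(Y)$ at time $\tau$. Integration in $\tau'$ gives the factor $T$.
\end{proof}

\end{document}
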